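\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\nn}{\mathsf{n}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\gap}{gap}

\title{Gaps between zeros of $L$-functions of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove unconditionally that infinitely many cuspidal automorphic $L$-functions over $\Q$ have no nontrivial zero in a fixed horizontal strip. Hence the theorem of Littlewood and Siegel that gaps between zeros shrink as the conductor grows does not hold uniformly in the degree. The main tool is a formula for the $2n$-th moment of a family on $\GL(n)$ whose error term is exponentially small and uniform in $n$.
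\end{abstract}

\maketitle

\section{Introduction and statement of results}

\subsection{Zero-free horizontal strips}
Let $\pi$ be a unitary cuspidal automorphic representation of $\GL_n(\A)$, where $\A$ is the adele ring of $\Q$. Let $q_\pi$ be its conductor and $\kappa_1,\dots,\kappa_n$ its archimedean parameters, and write
\[
\Lambda(s,\pi)=q_\pi^{s/2}L(s,\pi_\infty)L(s,\pi),\qquad C(t,\pi)=q_\pi\prod_{j=1}^n(3+|it+\kappa_j|).
\]
By a zero we always mean a zero of $\Lambda(s,\pi)$.

Littlewood \cite{Li} proved that the gaps between the ordinates of the zeros of $\zeta(s)$ tend to zero. Siegel \cite{Si} proved the analogue for Dirichlet $L$-functions of growing conductor. For $L$-functions of degree $n$, Zhao \cite{Zh} finds an ordinate within
\begin{equation}\label{eq:zhao}
O\big(1/\log\log\log C(t,\pi)^{1/n}\big)
\end{equation}
of $t$, provided that $C(t,\pi)^{1/n}$ is large. Under the generalized Riemann hypothesis (GRH), Carneiro, Chandee and Milinovich \cite{CCM} bound the lowest zero by $O(1/\log\log C(0,\pi)^{3/n})$. Neither bound tends to zero if the conductor grows only exponentially with the degree. In that range one has absolute upper bounds for the gaps, such as $41.54$ under GRH \cite{Mi,Bober,KRZ}.

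This leaves a basic question. Given $c>0$, are there only finitely many cuspidal $L$-functions, up to vertical shifts, with a gap of length $c$? We show that the answer is no.

\begin{theorem}\label{thm:strip}
There are absolute constants $c,C>0$ with the following property. For every sufficiently large $n$ there is a unitary cuspidal representation $\pi$ of $\GL_n(\A)$ with $2^n\le q_\pi\le C^n$ such that
\[
\Lambda(s,\pi)\neq0\qquad\text{whenever }|\im s|\le c.
\]
\end{theorem}

In particular, the exponent $1/n$ in \eqref{eq:zhao} cannot be dropped. The earlier constructions of large gaps that we know of produce a bounded multiple of the mean spacing, which has order $1/\log C(t,\pi)$; see for instance \cite[\S2]{CIS}.

\begin{remark}
We centre the strip on the real axis by twisting $\pi$ by a character $|\det|^{it}$. The invariant content of the theorem is the length of the gap. We have not computed a numerical value of $c$.
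\end{remark}

The proof rests on a moment formula. Let $q$ be a power of $3$, and let $\mathcal F_n(q)$ be the set of unitary cuspidal representations of $\GL_n(\A)$ of conductor $Q=2^nq$ that are spherical at infinity. Different twists by $|\det|^{it}$ count as different members. Put
\[
X=\log(Q/2),\qquad \xi(s)=\Gamma_\R(s)\zeta(s),\qquad Z(z)=(2-2^{-z})\xi(1+z),
\]
where $\Gamma_\R(s)=\pi^{-s/2}\Gamma(s/2)$. The only pole of $Z$ is at $0$, and it has residue $1$. For $A=(\alpha_1,\dots,\alpha_n)$ and $B=(\beta_1,\dots,\beta_n)$, let $\Sigma=\sum_j(\alpha_j+\beta_j)$ and
\begin{align*}
\mathcal Z(A,B)&=e^{X\Sigma/2}(1-3^{-n-\Sigma})\prod_{i,j}Z(\alpha_i+\beta_j),\\
M(A,B)&=\sum_{\substack{U\subseteq A,\ V\subseteq B\\|U|=|V|}}\mathcal Z\big((A\setminus U)\cup(-V),\,(B\setminus V)\cup(-U)\big).
\end{align*}
The function $M$ is symmetric in the $2n$ variables $(A,-B)$ and has at most simple poles where two of them coincide. It is therefore entire.

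\begin{theorem}\label{thm:moment}
There is an absolute constant $\lambda_0$ with the following property. If $n\ge2$ and $q\ge e^{\lambda_0n}$ is a power of $3$, then there is a positive measure $\mu$ on $\mathcal F_n(q)$ such that for $|\alpha_j|,|\beta_j|\le1$,
\[
\int\prod_{j=1}^n\Lambda(\tfrac12+\alpha_j,\pi)\Lambda(\tfrac12+\beta_j,\widetilde\pi)\,d\mu(\pi)=M(A,B)+O\big(\exp(-n^2q^{1/(5n)})\big).
\]
The implied constant is absolute.
\end{theorem}

The main term has the shape predicted by Conrey, Farmer, Keating, Rubinstein and Snaith \cite{CFKRS}. We apply Parseval's identity to a Rankin--Selberg period for $\GL(n)\times\GL(n)$, as in the work on second moments by Blomer \cite{Bl}, Jana \cite{Ja}, and Dobrowolski, Jana and Nunes \cite{DJN}. In those papers $n$ is fixed, whereas we need $n\asymp\log q$.

To deduce Theorem \ref{thm:strip}, we weight the family by $\prod_{j<n}|\Lambda(\frac12+\alpha_j,\pi)|^2$, with the $\alpha_j$ on a small semicircle. This product acts as a resonator in the sense of Soundararajan \cite{So}. We choose the $\alpha_j$ so that it repels all but boundedly many zeros from a strip, and we verify this with the one remaining shift and Jensen's formula.

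\subsection{Applications}

\subsubsection{Ordering $L$-functions by their largest gap}
Let $\gap(\pi)$ be the supremum of the heights of the horizontal strips that contain no zero. Bober et al.\ \cite[\S2]{Bober} discuss Farmer's proposal to list all cuspidal $L$-functions by their lowest zero or, more invariantly, by their largest gap. Assuming GRH, they ask whether the largest gaps are dense in the interval from $0$ to their supremum \cite[Question 2.3]{Bober}. They also raise the possibility that two entries of the list have infinitely many others between them.

\begin{theorem}\label{thm:list}
For every $0<u\le1$ there is $c(u)>0$ such that, for all $n\ge n_0(u)$, some unitary cuspidal representation $\pi$ of $\GL_n(\A)$ satisfies
\[
c(u)\le\gap(\pi)\le u.
\]
Under GRH one can take $c(u)=cu$ with an absolute constant $c>0$.
\end{theorem}

Apply this with $u=1$ and again with some $u<c(1)$. It follows that there is an $L$-function which is separated from $\zeta(s)$ by infinitely many others, so the ordering by largest gap cannot be written as a list. Under GRH, Theorem \ref{thm:list} answers \cite[Question 2.3]{Bober} up to a bounded factor. We do not settle that question in its exact form.

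\subsubsection{Large gaps in fixed degree}
For fixed $n$ and $q\to\infty$, we obtain gaps that are $\gg n$ times the spacing $2\pi/\log q$.

\begin{theorem}\label{thm:disc}
There are absolute constants $c,C,n_0>0$ such that if $n\ge n_0$ and $q\ge C^n$ is a power of $3$, then some $\pi\in\mathcal F_n(q)$ has no zero in the disc $|s-\frac12|\le cn/\log q$.
\end{theorem}

\section{Properties of Eisenstein series and Whittaker functions}

From now on $c$ and $C$ denote positive absolute constants that may change from line to line. We assume that $\lambda=(\log q)/n$ exceeds a large absolute constant.

Let $G=\GL_n$ and $[G]=G(\Q)\backslash G(\A)$; we do not divide by the centre. Let $T$ be the diagonal torus, $N$ the upper triangular unipotent group, and $K=\mathrm O(n)\prod_pK_p$ with $K_p=G(\Z_p)$. In Iwasawa coordinates $g=\nn ak$ we use the measure $\delta(a)^{-1}d\nn\,da\,dk$, where $K$, $\Q\backslash\A$ and $\Q^\times\backslash\A^1$ have volume $1$. We write $|a_i|$ for the idele norms of the entries of $a$. The standard character of $\Q\backslash\A$ is $\psi$, and $\psi(\nn)=\psi(\sum\nn_{i,i+1})$. We write $e_n$ for the last standard row vector and $e_1$ for the first standard column vector. The same notation is used on $\GL_l$ for $l\le n$.

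For an adelic row or column vector $v$, let $\varphi_0(v)=e^{-\pi|v_\infty|^2/4}\mathbf 1_{6^{-1}\widehat\Z^n}(v_{\rm fin})$. Summing over one coordinate at a time gives
\begin{equation}\label{eq:theta}
\begin{aligned}
\vartheta(g)&:=\sum_{v\in\Q^n}\varphi_0(vg)\le C^n\prod_i(1+|a_i|^{-1}),\\
\vartheta^*(g)&:=\sum_{b\in\Q^n}\varphi_0(g^{-1}b)\le C^n\prod_i(1+|a_i|).
\end{aligned}
\end{equation}

\subsection{Eisenstein series}
Let $\St$ be the Steinberg representation of $G(\F_2)$, realized by real orthogonal matrices and viewed as a representation of $K$. Let $v_0$ be a real unit vector fixed by the Borel subgroup. Define
\[
f_A(\nn ak)=\delta(a)^{1/2}\prod_i|a_i|^{\alpha_i}\,\St(k)^{-1}v_0,\qquad
\mathbf c(A)=\prod_i2^{(1-i)\alpha_i}\prod_{i<j}\tfrac12Z(\alpha_i-\alpha_j),
\]
and, in the region of absolute convergence,
\[
E(g,A)=\mathbf c(A)\sum_{\gamma\in TN(\Q)\backslash G(\Q)}f_A(\gamma g).
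\]
Let $z=\alpha_i-\alpha_{i+1}$. By \cite[Theorem 3.4]{Ca}, the intertwining operator for the $i$-th simple reflection acts on $f_A$ through the scalar
\begin{equation}\label{eq:scalar}
\frac{\xi(z)}{\xi(1+z)}\cdot\frac{2^{-z}-2^{-1}}{1-2^{-1-z}}=2^{-z}\frac{Z(-z)}{Z(z)}.
\end{equation}
Hence $E$ is symmetric in $A$. Its constant term along the parabolic subgroup $P$ of type $(n-l,l)$, evaluated at $\mathrm{diag}(g_1,g_2)$, is
\begin{equation}\label{eq:ct}
\delta_P^{1/2}\sum_{U\subseteq A,\ |U|=l}\Big(\prod_{\alpha\in A\setminus U}\prod_{\alpha'\in U}2^{-1-\alpha'}Z(\alpha-\alpha')\Big)E(g_1,A\setminus U)\otimes E(g_2,U).
\end{equation}

The scalar \eqref{eq:scalar} is holomorphic and of polynomial growth in $\re z\ge0$, and it has modulus $1$ on $\re z=0$. We may therefore move the inner product formula for pseudo-Eisenstein series \cite[II.2.1]{MW} to the unitary axis without meeting a pole. Put $dA=\prod_jd\alpha_j/(2\pi i)$. For $H$ entire and rapidly decaying in vertical strips, let $\mathcal E_H(g)=\sum_\gamma\int H(A)f_A(\gamma g)\,dA$. Then
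\begin{equation}\label{eq:inner}
\langle\mathcal E_H,\mathcal E_{H'}\rangle=\sum_{w\in S_n}\int_{(i\R)^n}m_w(A)H(A)\overline{H'(wA)}\,dA,\qquad|m_w(A)|=1.
\end{equation}

Let $\Delta(A)=\prod_{i<j}(\alpha_i-\alpha_j)$. By a \emph{test function} we mean
\begin{equation}\label{eq:test}
h(A)=\Delta(A)\prod_j\alpha_j^{\nu_j}e^{n\alpha_j^2-x_j\alpha_j},\qquad x\in\R^n,\quad\nu_j\in\{0,1,\dots,3n\}.
\end{equation}
We put $|x|=\sum|x_j|$, and we attach to $h$ the rapidly decreasing function
\[
F=\int h(A)E(\cdot,A)\,dA=\mathcal E_{h\mathbf c}.
\]
The function $zZ(z)$ is entire and bounded in vertical strips. Thus $h\mathbf c$ is entire, and for $|\re\alpha_j|\le7$,
\begin{equation}\label{eq:hbound}
|h(A)|+|h(A)\mathbf c(A)|\le\exp\Big(Cn^2-\sum_jx_j\re\alpha_j-\frac n2\sum_j(\im\alpha_j)^2\Big).
\end{equation}
The same bound holds if some of the factors of $\mathbf c$ are omitted.

\begin{lemma}\label{lem:L2}
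We have $\int_{[G]}|F|^2\,\vartheta\,(\vartheta^*)^2\,dg\le\exp(Cn^2+6|x|)$.
\end{lemma}

\begin{proof}
By \eqref{eq:hbound} and a contour shift, the function $y\mapsto\int h(A)\mathbf c(A)e^{A\cdot y}dA$ on $\R^n$ is bounded by $\exp(Cn^2+3|x|-3|y|)$. Split it by a smooth partition of unity into pieces supported on cubes of side $2$ with centres $y\in\Z^n$. By \eqref{eq:inner}, the corresponding piece of $F$ has $L^2$-norm at most $\exp(Cn^2+3|x|-3|y|)$. By \eqref{eq:theta}, we have $\vartheta(\vartheta^*)^2\le C^ne^{2|y|}$ on its support. Now sum over $y$.
\end{proof}

\subsection{Whittaker functions}
The $\psi$-Whittaker coefficient of $E(\cdot,A)$ on $\GL_l$ is a product $W_A=W_{A,\infty}\prod_pW_{A,p}$, and it is entire in $A$. For odd $p$ the factor is the spherical Whittaker function with $W_{A,p}(1)=1$. The factor at $2$ is $\prod_i2^{(1-i)\alpha_i}$ times the Jacquet integral of $f_A$. At infinity we have Givental's formula (see \cite{GKLO,IS}): for $a=\mathrm{diag}(e^{y_1},\dots,e^{y_l})$,
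\begin{equation}\label{eq:givental}
W_{A,\infty}(a)=2^{l(l-1)/2}\delta(a)^{1/2}\int\exp\Big(\sum_{k=1}^l\alpha_k\Big(\sum_iy_{k,i}-\sum_iy_{k-1,i}\Big)-S\Big)\prod_{i\le k<l}dy_{k,i},
\end{equation}
where $y_{l,i}=y_i$ and
\[
S=\pi\sum_{i\le k<l}\big(e^{2(y_{k+1,i}-y_{k,i})}+e^{2(y_{k,i}-y_{k+1,i+1})}\big).
\]

Fix an irreducible cuspidal representation $\tau$ of $G(\F_2)$. Let $\Pi$ be the $\tau$-isotypic projection for right translation by $K_2$, applied coordinatewise to vector-valued functions. Let $\varphi_2$ be the indicator function of $e_n+2\Z_2^n$.

\begin{lemma}\label{lem:two}
The function $J=\Pi\big(W_{A,2}(g)\varphi_2(e_ng)|\det g|^{1/2}\big)$ on $G(\Q_2)$ does not depend on $A$. Its $L^2$-norm on $N(\Q_2)\backslash G(\Q_2)$ lies between $e^{-Cn^2}$ and $e^{Cn^2}$.
\end{lemma}

\begin{proof}
Let $t=\mathrm{diag}(2^{1-n},\dots,2^{-1},1)$. The character $\psi_1(\nn)=\psi(t\nn t^{-1})$ induces the generic character of $N(\F_2)$. If $|a_i/a_{i+1}|_2>1$ for some $i$, then $J(tak)=0$, because $J$ is invariant under the principal congruence subgroup of level $2$. If $|a_i/a_{i+1}|_2<1$, then $k\mapsto J(tak)$ is left invariant under a unipotent radical of $G(\F_2)$, and it vanishes because $\tau$ is cuspidal. Taking $\varphi_2$ into account, we see that $J$ is supported on $N(\Q_2)tK_2$.

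With $w_0$ the long Weyl element, a change of variables gives
\[
W_{A,2}(tk)=\delta(t)^{1/2}\int_{N(\Q_2)}f_A(w_0\nn k)\psi_1^{-1}(\nn)\,d\nn.
\]
Average first over $N(\Z_2)$. The resulting section, restricted to $K_2$, is supported on the big Bruhat cell modulo $2$, so only $\nn\in N(\Z_2)$ contribute. Hence $W_{A,2}(tk)=\delta(t)^{1/2}\St(k)^{-1}v_1$, where $v_1$ is the average of $\psi_1^{-1}(\nn)\St(w_0\nn)^{-1}v_0$ over $N(\F_2)$. This proves the independence of $A$ and the upper bound.

Since $\St$ is generic, $v_1\ne0$. As a function on flags, $v_0$ is proportional to $(-2)^{-\mathrm{length}}$, and $\psi_1$ takes the values $\pm1$. Clearing denominators therefore gives $|v_1|\ge e^{-Cn^2}$. The Bessel function of $\tau$ is bounded by $1$, and on the stabilizer of $e_n$ it equals $\psi_1\mathbf 1_{N(\F_2)}$ \cite{Ge}. Pairing $J(t\,\cdot)$ with it gives the lower bound.
\end{proof}

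The next lemma is the source of the small error term.

\begin{lemma}\label{lem:whit}
Let $1\le i\le l\le n$ and $\sigma\in\{2,6\}$, and let $\re\alpha_j=\sigma_j:=\sigma+(l-j)/n$ for $j\le l$. With integration over $N(\A)\backslash\GL_l(\A)$, we have
\begin{align}
\int|W_A(g)|^2\varphi_0(e_lg)\prod_j(1+|a_j|)\,dg&\le e^{Cn^2},\label{eq:W1}\\
\int|W_A(g)|^2\varphi_0(e_lg)\exp\Big(-\frac{q|a_l|}{12|a_i|}\Big)dg&\le\exp\big(Cn^2-\tfrac18n^2e^{\lambda/4}\big).\label{eq:W2}
\end{align}
\end{lemma}

\begin{proof}
At an odd prime, $W_{A,p}$ is supported on $|a_j|_p\le|a_{j+1}|_p$. By the unramified Rankin--Selberg computation, the local integrals of $|W_A|^2\varphi_0$ at the odd primes have product at most $C^n\zeta(4)^{n^2}$.

At $2$, the support satisfies $|a_j|_2\le2|a_{j+1}|_2$. At both $2$ and $\infty$, we put absolute values inside the Jacquet integral and use the Gindikin--Karpelevich formula. This bounds the local factor by
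\begin{equation}\label{eq:GK}
\delta(a)^{1/2}\prod_j|a_j|^{\sigma_{l+1-j}}\prod_{j<k}\frac{Cn}{k-j}\le e^{Cn^2}\delta(a)^{1/2}\prod_j|a_j|^{\sigma_{l+1-j}},
\end{equation}
with local absolute values. So the finite places contribute at most $e^{Cn^2}$ in total. Moreover, on the support of the integrand, the finite parts of $|a_j|$ and of $|a_i|/|a_l|$ are at most $3\cdot2^n$.

At infinity, let $S_0=S_0(y)$ be the infimum of $S$ in \eqref{eq:givental}, and use $e^{-S}\le e^{-S_0/2}e^{-S/2}$. Translating each $y_{k,j}$ by $\frac12(k+1-2j)\log2$ turns $S/2$ into $S$ and preserves the row sums. Applying \eqref{eq:GK} with the real parameters $\sigma_j$, we obtain
\begin{equation}\label{eq:Winf}
\delta(a)^{-1}|W_{A,\infty}(a)|^2\le e^{Cn^2-S_0}\prod_je^{2\sigma_{l+1-j}y_j}.
\end{equation}
Let $D=\max_{j\le k}(y_j-y_k)/n$. We claim that
\begin{equation}\label{eq:action}
S_0\ge\tfrac14n^2e^{D/2}\qquad\text{if }D\ge8.
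\end{equation}
Choose $j<k$ maximizing $(y_j-y_k)/\sqrt{k-j}$, and put $m=k-j$. The maximum is at least $D\sqrt n$. For each integer $0\le d\le m/16$, maximality gives
\[
y_{j+d}-y_{k-d}\ge(y_j-y_k)\big(1-2\sqrt{d/m}\big)\ge\tfrac12D\sqrt{nm}.
\]
Put $m'=m-2d$. Join $y_{l,j+d}$ to $y_{l-m',j+d}$ by lowering the first index, and continue to $y_{l,k-d}$ by raising both indices. This path selects $2m'$ terms of $S$ whose exponents add up to $2(y_{j+d}-y_{k-d})$. By convexity, their sum is at least $2\pi m'\exp(\frac12D\sqrt{n/m})$. Different $d$ select disjoint sets of terms, so
\[
S\ge\tfrac14m^2\exp\big(\tfrac12D\sqrt{n/m}\big).
\]
For $D\ge8$ the right side decreases in $m\le n$. This proves \eqref{eq:action}.

Since $y_j\le y_l+nD$, it follows from \eqref{eq:action} that
\[
\exp\big(-\tfrac12S_0-\tfrac\pi4e^{2y_l}\big)\le e^{Cn^2}\prod_je^{-20\max(y_j,0)}.
\]
With \eqref{eq:Winf}, this proves \eqref{eq:W1} and leaves a factor $e^{-S_0/2}$ to spare. If $D>\lambda/2$, that factor is at most $\exp(-\frac18n^2e^{\lambda/4})$. If $D\le\lambda/2$, then $|a_i|/|a_l|\le3\cdot2^nq^{1/2}$, and the exponential weight in \eqref{eq:W2} is at most $\exp(-n^2e^{\lambda/4})$. This proves \eqref{eq:W2}.
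\end{proof}

\subsection{Partial Fourier expansions}
Let $N_r\subseteq N$ consist of the matrices whose upper left $(n-r)\times(n-r)$ block is the identity. Let $P_m\subseteq\GL_m$ be the stabilizer of $e_m$, placed in the upper left corner. For $1\le r\le n$ put
\[
\mathcal X_r=P_{n-r+1}(\Q)N_{r-1}(\A)\backslash G(\A),\qquad\mathcal Y_r=\GL_{n-r}(\Q)N_r(\A)\backslash G(\A).
\]
For a function $F$ on $[G]$, let $F_r$ be its $\psi$-Fourier coefficient along $N_{r-1}$. Let $F_r^0$ be the constant term of $F_r$ along the unipotent radical of $P_{n-r+1}$. Thus $F_r^0$ is the constant term of $F$ of type $(n-r,r)$, followed by the Whittaker coefficient on $\GL_r$.

Let $\omega$ be a scalar or matrix weight on $\mathcal Y_r$. Parseval's identity on $(\Q\backslash\A)^{n-r}$ gives
\begin{equation}\label{eq:step}
\int_{\mathcal X_r}\langle\omega F_r,F'_r\rangle=\int_{\mathcal Y_r}\langle\omega F_r^0,F_r'^{\,0}\rangle+\int_{\mathcal X_{r+1}}\langle\omega F_{r+1},F'_{r+1}\rangle,
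\end{equation}
where the last term is absent for $r=n$.

\section{Proof of Theorem \ref{thm:moment}}

Let $\varphi$ be the Schwartz function on $\A^n$ with components $e^{-\pi|v|^2}$ at infinity, $\varphi_2$ at $2$, $\mathbf 1_{\Z_p^n}$ at $p\ge5$, and
\[
\varphi_3=\mathbf 1_{e_n+q\Z_3^n}-\tfrac13\mathbf 1_{(1+(q/3)\Z_3)e_n+q\Z_3^n}.
\]
Put $\theta(g)=|\det g|^{1/2}\sum_{v\in\Q^n}\varphi(vg)$, and let $V_q\le q^n$ be the number of primitive vectors modulo $q$. Let $F,F'$ be attached to test functions $h,h'$ with parameters $x,x'$. We compute
\[
I(h,h')=V_q\int_{[G]}\langle\Pi(F\theta),F'\theta\rangle\,dg
\]
in two ways.

\subsection{The spectral side}
The function $\Pi(F\theta)$ is square integrable. It is cuspidal because $\tau$ is cuspidal. If $\Xi$ is an $\St$-valued, $\tau$-isotypic cusp form, then Rankin--Selberg unfolding gives
\[
\langle F\theta,\Xi\rangle=\int h(A)\ell_A(\Xi)\,dA,\qquad
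\ell_A(\Xi)=\int_{N(\A)\backslash G(\A)}\langle W_A,W_\Xi\rangle\varphi(e_ng)|\det g|^{1/2}dg,
\]
with $\re\alpha_j\ge2$. Suppose that the coordinates of $\overline\Xi$ lie in $\pi$, and consider the local integrals.

At infinity and at $p\ge5$ only spherical vectors contribute. The local integral is a constant times $\prod_jL(\frac12+\alpha_j,\pi_p)$; at infinity this is Stade's formula \cite{St}.

At $2$, the representation $\pi_2$ is supercuspidal of depth zero. It has conductor $2^n$ and $L$-factor $1$, and the local integral is independent of $A$ by Lemma \ref{lem:two}.

At $3$, the vector must be fixed by the stabilizer in $K_3$ of $e_n$ modulo $q$. The central character must have conductor exactly $q$, since $\varphi_3$ has mean zero under the scalars $1+(q/3)\Z_3$. So $\pi_3$ has conductor $q$, and the vector is its newvector. The Schur polynomial formula for the newvector \cite{Miy} and Cauchy's identity again give a constant times $\prod_jL(\frac12+\alpha_j,\pi_3)$.

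Parseval's identity therefore provides a positive measure $\mu$ on $\mathcal F_n(q)$, independent of $h$ and $h'$, such that
\[
I(h,h')=\int\mathcal R_\pi(h)\mathcal R_{\widetilde\pi}(h')\,d\mu(\pi),\qquad
\mathcal R_\pi(h)=\int h(A)\prod_jQ^{-\alpha_j/2}\Lambda(\tfrac12+\alpha_j,\pi)\,dA.
\]

We need a crude bound for the moments of $\mu$. For a cuspidal function $\Xi\in L^2([G])$ we have $\|\Xi\|^2\ge\int_{\mathcal X_1}|\Xi|^2\varphi_0(e_ng)/\vartheta(g)\,dg$. Apply \eqref{eq:step} for $r=1,\dots,n-1$. At each step, first replace $1/\vartheta$ by its infimum over left translates by $N_r(\A)$, and then discard the integral over $\mathcal Y_r$. By \eqref{eq:theta}, this gives
\[
\int_{N(\A)\backslash G(\A)}|W_\Xi|^2\varphi_0(e_ng)\prod_j(1+|a_j|^{-1})^{-1}dg\le C^n\|\Xi\|^2.
\]
By Cauchy--Schwarz and \eqref{eq:W1}, the functional $\ell_A$ has norm at most $e^{Cn^2}$ when $\re\alpha_j=6+(n-j)/n$. For these $A$ we conclude that
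\[
\int\prod_j|\Lambda(\tfrac12+\alpha_j,\pi)|^2d\mu(\pi)\le q^{Cn}.
\]
By the functional equation, we may change the signs of any of the $\re\alpha_j$. Shifting contours for each $\pi$ gives
\begin{equation}\label{eq:apriori}
\|\mathcal R_\pi(h)\|_{L^2(\mu)}\le q^{Cn}e^{-6|x|}.
\end{equation}
By Fourier inversion in $x$, and the maximum principle to remove $\Delta$, the integral
\[
\mathcal K(A,B)=Q^{-\Sigma/2}\int\prod_j\Lambda(\tfrac12+\alpha_j,\pi)\Lambda(\tfrac12+\beta_j,\widetilde\pi)\,d\mu(\pi)
\]
converges absolutely and is holomorphic for $|\re\alpha_j|,|\re\beta_j|<6$. We have
\[
I(h,h')=\iint h(A)h'(B)\mathcal K(A,B)\,dA\,dB.
\]
Since the root numbers of $\pi$ and $\widetilde\pi$ are mutually inverse,
\begin{equation}\label{eq:sym}
Q^{\Sigma/2}\mathcal K(A,B)\text{ is symmetric in the $2n$ variables }(A,-B).
\end{equation}

\subsection{The geometric side}
Let $\chi_\tau$ be the character of $\tau$, and put
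\[
\varphi'(v)=\dim\tau\int_{K_2}\overline{\chi_\tau(k)}\,\varphi(vk)\,\St(k)^{-1}dk.
\]
Then $\Pi(F\theta)(g)=|\det g|^{1/2}\sum_v\varphi'(vg)F(g)$. Write the summation variable in the second theta function as $v+w$, average over $K_3$, and apply Poisson summation in $v$. This gives
\[
I(h,h')=\int_{[G]}\langle\Theta F,F'\rangle\,dg,\qquad\Theta(g)=\sum_{b,w\in\Q^n}\Phi(g^{-1}b,wg),
\]
where $\Phi(b,w)$ is the Fourier transform in $v$ of $V_q\int_{K_3}\varphi'(vk)\varphi((v+w)k)\,dk$. Before the Fourier transform, the factor at $3$ is
\begin{equation}\label{eq:three}
\mathbf 1(v\text{ primitive})\Big(\mathbf 1(w\in q\Z_3^n)-\tfrac13\mathbf 1\big(w\in\tfrac q3\Z_3v+q\Z_3^n\big)\Big).
\end{equation}
This depends only on $v$ modulo $3$ and on $w/q$, and no other factor depends on $q$. The factor of $\Phi$ at infinity is $2^{-n/2}e^{-\pi(|b|^2+|w|^2)/2-\pi iwb}$. Hence
\begin{equation}\label{eq:Phi}
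\|\Phi(b,w)\|\le2^{n^2}\varphi_0(b)^2\varphi_0(w)^2\,\mathbf 1\big(w_{\rm fin}\in\tfrac q6\widehat\Z^n\big).
\end{equation}

Let $\Theta'$ be the part of $\Theta$ with $w=0$. For $0\le r\le n$, let
\[
\Theta_r(g)=\sum_{b\in\Q^{n-r}\times\{0\}^r}\Phi(g^{-1}b,e_ng),\qquad
\vartheta_r^*(g)=\sum_{b\in\Q^{n-r}\times\{0\}^r}\varphi_0(g^{-1}b).
\]
For $r\ge1$ these are functions on $\mathcal Y_r$. The terms with $w\ne0$ unfold to $\int_{\mathcal X_1}\langle\Theta_0F,F'\rangle$. On $\mathcal X_r$ we replace $\Theta_{r-1}$ by $\Theta_r$ and then apply \eqref{eq:step}. Doing this for $r=1,\dots,n$ gives
\begin{equation}\label{eq:geom}
I(h,h')=\int_{[G]}\langle\Theta'F,F'\rangle+\sum_{r=1}^n\int_{\mathcal Y_r}\langle\Theta_rF_r^0,F_r'^{\,0}\rangle+\sum_{r=1}^n\mathrm{Err}_r,
\end{equation}
where $\mathrm{Err}_r=\int_{\mathcal X_r}\langle(\Theta_{r-1}-\Theta_r)F_r,F_r'\rangle$. All integrals converge absolutely by Lemma \ref{lem:L2} and \eqref{eq:step}.

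\begin{lemma}\label{lem:error}
We have $|\mathrm{Err}_r|\le\exp\big(Cn^2-\frac1{16}n^2e^{\lambda/4}+3|x|+3|x'|\big)$.
\end{lemma}

\begin{proof}
Put $j=n-r+1$. In $\Theta_{r-1}-\Theta_r$, the last nonzero coordinate of $b$ is $b_j$. By the product formula and the support condition in \eqref{eq:Phi}, the archimedean parts of $g^{-1}b$ and $e_ng$ have lengths at least $1/(6|a_j|)$ and $q|a_n|/6$. Therefore
\[
\|\Theta_{r-1}(g)-\Theta_r(g)\|\le2^{n^2}\varepsilon(g)\,\vartheta^*_{r-1}(g)\,\varphi_0(e_ng),\qquad
\varepsilon(g)=\exp\Big(-\frac{q|a_n|}{24|a_j|}\Big).
\]
By Cauchy--Schwarz,
\[
|\mathrm{Err}_r|^2\le4^{n^2}\int_{\mathcal X_r}|F_r|^2\varepsilon^2\varphi_0(e_ng)\,dg\int_{\mathcal X_r}|F'_r|^2(\vartheta^*_{r-1})^2\varphi_0(e_ng)\,dg.
\]
The functions $\vartheta_r^*$ decrease with $r$. So by \eqref{eq:step}, the second integral is at most $\int_{[G]}|F'|^2(\vartheta^*)^2\vartheta$, which Lemma \ref{lem:L2} bounds.

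Again by \eqref{eq:step}, the first integral equals $\sum_{l\ge r}\int_{\mathcal Y_l}|F_l^0|^2\varepsilon^2\varphi_0(e_ng)\,dg$. Here $F_l^0$ is the integral of $h$ against \eqref{eq:ct}, with $E(g_2,U)$ replaced by $W_U(g_2)$. For each $U$, move the variables in $U$ to the contours of Lemma \ref{lem:whit} with $\sigma=2$. For fixed values of these variables, the integral over $A\setminus U$ is a pseudo-Eisenstein series in $g_1$, whose norm we bound by \eqref{eq:inner} and \eqref{eq:hbound}. We bound the integral over $g_2$ by \eqref{eq:W2}. By Minkowski's inequality, the first integral is at most $\exp(Cn^2-\frac18n^2e^{\lambda/4}+6|x|)$.
\end{proof}

In each main term of \eqref{eq:geom}, we separate $b=0$ and unfold the sum over $b\ne0$ to $b=e_1$. The weight is now left invariant under $N(\A)$. We may therefore iterate the mirror image of \eqref{eq:step}, starting in the upper left corner, with no further error. The main terms become
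\[
\sum_{r'+m+r=n}I_{r',m,r}(h,h').
\]
In $I_{r',m,r}$, the functions $F$ and $F'$ are replaced by their constant terms of type $(r',m,r)$, followed by the Whittaker coefficients on the two outer blocks. The weight is $\Phi(g^{-1}e_1,e_ng)$, with the first argument replaced by $0$ if $r'=0$ and the second replaced by $0$ if $r=0$.

\emph{Terms with $m>0$.} The weight does not depend on the middle block. By \eqref{eq:ct}, the integral over $[\GL_m]$ is a sum of inner products of pseudo-Eisenstein series. By \eqref{eq:inner}, $I_{r',m,r}$ is thus an integral of $h(A)h'(B)$ over a set on which $\prod_{i,j}(\alpha_i+\beta_j)$ vanishes. It is zero on every linear combination of products $h(A)h'(B)$ that is divisible by this polynomial.

\emph{Terms with $m=0$.} By \eqref{eq:ct} we get a sum over $U\subseteq A$ and $V\subseteq B$ with $|U|=|V|=r$. Move the variables in $U$ and $V$ to the right and the others to the left. Each summand is then an Euler product of Rankin--Selberg integrals on $\GL_r$ and $\GL_{r'}$. By \eqref{eq:three}, translating the $\GL_r$-variable by the scalar $q\in\Q_3^\times$ removes the dependence on $q$. The sum of these terms is therefore
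\[
\sum_{|U|=|V|}\iint h(A)h'(B)\,q^{-\Sigma(U,V)}Z_{U,V}(A,B)\,dA\,dB,
\]
where $\Sigma(U,V)$ is the sum of the elements of $U$ and $V$, and $Z_{U,V}$ is independent of $q$. Up to an exponential factor, $Z_{U,V}$ equals
\[
\prod_{\substack{\alpha\notin U\\\alpha'\in U}}Z(\alpha-\alpha')\prod_{\substack{\beta\notin V\\\beta'\in V}}Z(\beta-\beta')\prod_{\substack{\alpha\in U\\\beta\in V}}\xi(\alpha+\beta)\prod_{\substack{\alpha\notin U\\\beta\notin V}}\xi(-\alpha-\beta)
\]
times a rational function of $p^{\alpha_i}$ and $p^{\beta_j}$ for $p=2,3$. Here we use \cite{St} at infinity and the rationality of local integrals in families \cite[\S3]{CPS}.

We compute only $Z_{\emptyset,\emptyset}$. Apply the local functional equations \cite{JPSS}, whose $\gamma$-factors have product $1$. They undo the Fourier transform in $b$ and give the Rankin--Selberg integral at $s=1$. Its factor at $2$ is $\|J\|^2$. At $3$ the Schwartz function is $\frac23\mathbf 1(v\text{ primitive})$, by \eqref{eq:three}. At infinity it is $e^{-2\pi|v|^2}$, and Stade's formula gives $2^{-n}2^{-(n+\Sigma)/2}\prod_{i,j}\Gamma_\R(1+\alpha_i+\beta_j)$. Hence
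\begin{equation}\label{eq:Z0}
Z_{\emptyset,\emptyset}=\kappa\,2^{-\Sigma/2}(1-3^{-n-\Sigma})\prod_{i,j}Z(\alpha_i+\beta_j)=\kappa\,Q^{-\Sigma/2}\mathcal Z(A,B),
\end{equation}
where $e^{-Cn^2}\le\kappa\le e^{Cn^2}$ by Lemma \ref{lem:two}.

\subsection{Comparison}
Put $\mathcal K_0=\sum_{U,V}q^{-\Sigma(U,V)}Z_{U,V}$ and $P_0=\Delta(A)\Delta(B)\prod_{i,j}(\alpha_i+\beta_j)$. We run the following argument twice. Let $P$ be a multiple of $P_0$ such that every $PZ_{U,V}$ is entire, and consider
\[
\mathcal T(x,x')=\iint P\cdot(\mathcal K-\mathcal K_0)\prod_je^{n\alpha_j^2+n\beta_j^2-x_j\alpha_j-x'_j\beta_j}\,dA\,dB.
\]
For our choices of $P$, the factor multiplying $\mathcal K-\mathcal K_0$ is a finite linear combination of products of test functions. The terms with $m>0$ vanish, and the terms with $m=0$ cancel against $\mathcal K_0$. So Lemma \ref{lem:error} gives
\[
\mathcal T(x,x')\ll\exp\big(Cn^2-\tfrac1{16}n^2e^{\lambda/4}+3|x|+3|x'|\big).
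\]
On the other hand, \eqref{eq:apriori} and a contour shift in the $\mathcal K_0$-term give
\[
\mathcal T(x,x')\ll q^{Cn}e^{-6|x|-6|x'|}.
\]
Take the geometric mean of these bounds with weights $\frac13$ and $\frac23$, and apply Fourier inversion. We obtain
\begin{equation}\label{eq:compare}
P\cdot(\mathcal K-\mathcal K_0)\ll q^{Cn}\exp\big(-\tfrac1{48}n^2e^{\lambda/4}\big)\qquad(|\alpha_j|,|\beta_j|\le2).
\end{equation}

First fix $n$. Let $P$ be $P_0\prod_{i,j}((\alpha_i+\beta_j)^2-1)$ times a common denominator of the rational functions above; multiplying by this denominator only translates $x$ and $x'$. Then \eqref{eq:compare} holds with an implied constant depending on $n$. Let $q=3^k\to\infty$, and fix a generic point $(A,B)$. Then $\mathcal K-\mathcal K_0$ decays faster than any power of $q$, while $\mathcal K_0$ is a combination of the distinct exponentials $k\mapsto3^{-k\Sigma(U,V)}$. Comparing their coefficients in \eqref{eq:sym}, we find that every $Z_{U,V}$ is obtained from \eqref{eq:Z0} by swapping variables:
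\[
q^{-\Sigma(U,V)}Z_{U,V}=\kappa\,Q^{-\Sigma/2}\mathcal Z\big((A\setminus U)\cup(-V),(B\setminus V)\cup(-U)\big).
\]
Thus $\mathcal K_0=\kappa Q^{-\Sigma/2}M$ for all $q$.

It follows that $P=P_0$ is admissible. The coefficients of $\prod_{i,j}(\alpha_i+\beta_j)$ sum to $2^{n^2}$. For real parts at most $7$ in absolute value, we have
\[
|P_0\mathcal K_0|\le q^{Cn}\prod_j(1+|\alpha_j|)^{Cn}(1+|\beta_j|)^{Cn}.
\]
So \eqref{eq:compare} holds for $P_0$ with an absolute constant. Over a torus of polyradius $1$, the mean of $\log|P_0|$ is nonnegative, since this is true of each linear factor. By plurisubharmonicity, $\mathcal K-\mathcal K_0$ itself satisfies the bound \eqref{eq:compare} for $|\alpha_j|,|\beta_j|\le1$. Finally we replace $\mu$ by $\mu/\kappa$. Since $q^{Cn}=e^{C\lambda n^2}$ and $\lambda$ is large, Theorem \ref{thm:moment} follows. \qed

\section{Construction of the resonator}

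\subsection{Dominance of the first term}
We give a criterion for $M(A,\overline A)$ to be comparable to $\mathcal Z(A,\overline A)$. The expansion used in the proof is analogous to the Borodin--Okounkov formula for Toeplitz determinants \cite{BO}.

\begin{lemma}\label{lem:BO}
Let $\Omega$ be a finite union of open discs whose closure lies in $\{\re u>0,\ |u|\le\frac9{10}\}$, and let $\alpha_1,\dots,\alpha_n\in\Omega$ be distinct. Put
\[
f(u)=e^{-Xu}\prod_{j=1}^n\frac{Z(\alpha_j-u)}{Z(\overline{\alpha_j}+u)},\qquad
\mathcal J=\int_{\partial\Omega}|f(u)|\frac{|du|}{\re u}.
\]
Then $|M(A,\overline A)/\mathcal Z(A,\overline A)-1|\le e^{C\mathcal J}-1$.
\end{lemma}

\begin{proof}
By the residue theorem, the terms with $|U|=|V|=r$ contribute
\[
\frac1{r!^2(2\pi i)^{2r}}\oint\!\cdots\!\oint\frac{1-3^{-n-\Sigma+2\sum(u_i+v_i)}}{1-3^{-n-\Sigma}}\,\mathcal C(u,v)\prod_{i=1}^rf(u_i)\overline{f(\overline{v_i})}\,du_i\,dv_i
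\]
to $M/\mathcal Z$. Here the $u_i$ run over $\partial\Omega$, the $v_i$ run over its complex conjugate, and
\[
\mathcal C(u,v)=\frac{\prod_{i,j}Z(u_i+v_j)Z(-u_i-v_j)}{\prod_{i\ne j}Z(u_i-u_j)Z(v_i-v_j)}.
\]
The first quotient in the integral is at most $C^r$. It therefore suffices to prove that
\begin{equation}\label{eq:onsager}
|\mathcal C(u,v)|\le\prod_{i=1}^r\frac{100}{\re u_i\,\re v_i}.
\end{equation}

We use Onsager's method of smearing charges \cite{On}. Let $z_1,\dots,z_{2r}$ be the points $u_i$, with charge $\epsilon_k=1$, and the points $-v_i$, with charge $\epsilon_k=-1$. Spread each charge uniformly over the circle of radius $|\re z_k|/10$ about $z_k$. This gives a signed measure $\nu$ of mass zero in the unit disc. Let $\mathcal E=-\iint\log|z-z'|\,d\nu\,d\nu$ be its energy. With $Y(z)=zZ(z)$, we have
\[
\log|\mathcal C|=\sum_{k\ne l}\epsilon_k\epsilon_l\log|z_k-z_l|-\re\iint\log Y(z-z')\,d\nu\,d\nu.
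\]
Circles of opposite charge bound disjoint discs, so smearing does not change their term $\log|z_k-z_l|$. For equal charges, smearing can only increase it. Hence the first sum is at most $-\mathcal E+\sum_k\log(10/|\re z_k|)$. It remains to bound the double integral by $\mathcal E$.

The energy $\mathcal E$ is $1/(2\pi)$ times the Dirichlet integral of the potential of $\nu$. The part of this integral over $|z|>1$ gives $\mathcal E\ge\frac12\sum_{a\ge1}|\int z^ad\nu|^2/a$. By the binomial theorem,
\[
\Big|\iint(z-z')^j\,d\nu\,d\nu\Big|\le j2^j\mathcal E.
\]
The zeros $\omega$ of $Y$ are the points $\rho-1$, with $\rho$ a nontrivial zero of $\zeta$, and the points $-1+2\pi ik/\log2$ with $k\ne0$. They satisfy $|\omega|>9$ and $\sum|\omega|^{-2}<0.05+(\log2)^2/12<0.1$. Since $Y(z)Y(-z)=\prod_\omega(1-z^2/\omega^2)$, we get
\[
\Big|\iint\log Y(z-z')\,d\nu\,d\nu\Big|\le\mathcal E\sum_\omega\frac4{|\omega|^2-4}\le\mathcal E.
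\]
This proves \eqref{eq:onsager}.
\end{proof}

\subsection{Choice of the shifts}
Given $\alpha_1,\dots,\alpha_{n-1}$, we write
\[
\mathcal D(s)=e^{Xs/2}\prod_{j<n}Z(s+\overline{\alpha_j}).
\]

\begin{lemma}\label{lem:shifts}
Let $n$ exceed a suitable absolute constant. There are a number $\eta\asymp n/X$ and distinct points $\alpha_1,\dots,\alpha_{n-1}$, with $|\alpha_j|=\eta$ and $\re\alpha_j>0$, that have the following properties.
\begin{enumerate}
\item We have $\re(\mathcal D'/\mathcal D)(it)\ll1/\eta$ for $|t|\le\eta/2$.
\item Let $A=(\alpha_1,\dots,\alpha_{n-1},s)$. If $0<\re s\le\frac23$ and $|\im s|\le\eta/2$, then $M(A,\overline A)\ll\mathcal Z(A,\overline A)$. If $s=\eta/4$, then $M(A,\overline A)\ge\frac12\mathcal Z(A,\overline A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $H$ be a large constant, and let $m=\lceil Hn^{1/3}\rceil\le n$. Until $H$ is fixed, the implied constants do not depend on it. Given any points $\alpha_1,\dots,\alpha_{n-1}$ in the half-disc $\{\re\alpha\ge0,\ |\alpha|\le\frac1{10}\}$, put
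\[
\Psi(u)=Xu+\sum_{j<n}\big(\log Y(\overline{\alpha_j}+u)-\log Y(\alpha_j-u)\big)\qquad(|u|\le1).
\]
Then $\Psi'=X+O(n)$ and $\Psi''=O(n)$. Both $\Psi(u)$ and $u\Psi'(u)$ are purely imaginary on the imaginary axis. It follows that
\begin{equation}\label{eq:radial}
\re(u\Psi'(u))=(X+O(n))\re u.
\end{equation}

Since $X/n$ is large, there is a unique $\eta\asymp n/X$ with $\eta<\frac1{10}$ and
\[
\im(\Psi(i\eta)-\Psi(-i\eta))=\pi(n-1+2m).
\]
On the semicircle $\alpha=\eta e^{i\phi}$, $|\phi|\le\pi/2$, consider the measure $d\varpi=\pi^{-1}d\im\Psi(\alpha)$. By \eqref{eq:radial}, $d\varpi\asymp n\cos\phi\,d\phi$. Divide the semicircle into $n-1+2m$ arcs of mass $1$, and discard $m$ arcs at each end. The $\varpi$-midpoints of the remaining $n-1$ arcs depend continuously on $(\alpha_1,\dots,\alpha_{n-1})$. By Brouwer's fixed point theorem, we may choose the $\alpha_j$ to be equal to these midpoints.

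Let $\mathcal S$ be the union of the remaining arcs. Each of the two discarded ends has angular length $\asymp(m/n)^{1/2}$, so
\begin{equation}\label{eq:ends}
\int_{\text{one end}}\re\alpha\,d\varpi(\alpha)\asymp H^{3/2}\eta.
\end{equation}

The Green function of the right half-plane is
\[
\mathcal G(u,\alpha)=\log\Big|\frac{u+\overline\alpha}{u-\alpha}\Big|=\frac12\log\Big(1+\frac{4\re u\,\re\alpha}{|u-\alpha|^2}\Big).
\]
Consider the function equal to $\re\Psi(u)$ for $|u|\le\eta$ and to $\re\Psi(\eta^2/\overline u)$ for $|u|\ge\eta$. It vanishes on the imaginary axis and at infinity, and its Laplacian in the half-plane is $-2\pi\varpi$. So it equals $\int\mathcal G(u,\alpha)\,d\varpi(\alpha)$. By \eqref{eq:radial}, it is at most $\re\Psi(u)$ for $\eta\le|u|\le1$.

Put $f_0(u)=\overline{\mathcal D(-\overline u)}/\mathcal D(u)$, so that
\[
-\log|f_0(u)|=\re\Psi(u)-\sum_{j<n}\mathcal G(u,\alpha_j).
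\]
The sum differs from $\int_{\mathcal S}\mathcal G\,d\varpi$ by at most the total variation of $\mathcal G(u,\cdot)$ on $\mathcal S$. The level sets of $\mathcal G(u,\cdot)$ are circles, each of which meets $\mathcal S$ at most twice. So the variation is at most twice the maximum. For $\re u>0$ and $|u|\le1$ we conclude that
\begin{equation}\label{eq:f0}
-\log|f_0(u)|\ge\int_{\rm ends}\mathcal G(u,\alpha)\,d\varpi(\alpha)+O\Big(\max_{\alpha\in\mathcal S}\mathcal G(u,\alpha)\Big),
\end{equation}
with equality if $|u|<\eta$. For $|u|\le3\eta/4$ we have $\mathcal G(u,\alpha)\ll\re u\,\re\alpha/\eta^2$, and so $\log|f_0(u)|\ll H^{3/2}\re u/\eta$. Letting $\re u\to0$ proves (1), once $H$ is fixed.

For (2) we may assume by continuity that $s$ is not one of the $\alpha_j$. Choose points $z\in\mathcal S$, with $O(1)$ of them in each dyadic range of $\re z$, such that the discs $|u-z|<\re z/10$ cover $\mathcal S$. Let $\Omega$ be the union of the discs $|u-z|<\re z/5$ and the disc $|u-s|<\re s/5$. Each boundary circle has measure $O(1)$ for $|du|/\re u$.

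On $\partial\Omega$ we have $|u-\alpha|\gg\re\alpha$ for all $\alpha\in\mathcal S\cup\{s\}$. Hence the error term in \eqref{eq:f0} is $O(1)$, and $f(u)\ll|f_0(u)|$. On the circle about $z$, we have $\mathcal G(u,\alpha)\gg\re\alpha/\re z$ for $\alpha$ in the nearer end. By \eqref{eq:ends}, these circles contribute to $\mathcal J$ at most
\[
C\sum_z\exp(-cH^{3/2}\eta/\re z)\ll\exp(-cH^{3/2}).
\]
The circle about $s$ contributes $O(1)$ by \eqref{eq:f0}. If $s=\eta/4$, it contributes $O(\exp(-cH^{3/2}))$, because there $\mathcal G(u,\alpha)\gg\re\alpha/\eta$. Now fix $H$ large enough and apply Lemma \ref{lem:BO}.
\end{proof}

\section{Proofs of Theorems \ref{thm:strip}, \ref{thm:list} and \ref{thm:disc}}

Take $\eta$ and the $\alpha_j$ from Lemma \ref{lem:shifts}, and put $s_1=\eta/4$. For $A$ as in part (2) of that lemma, $\mathcal Z(A,\overline A)\ge e^{-Cn^2}$, since $|Z(z)|\gg1$ for $|z|\le2$. The error term in Theorem \ref{thm:moment} is therefore at most $\mathcal Z(A,\overline A)/4$. Also, up to a positive factor independent of $s$,
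\[
\mathcal Z(A,\overline A)\asymp|\mathcal D(s)|^2/\re s.
\]
Let $\mathbb E$ denote expectation for the probability measure on $\mathcal F_n(q)$ proportional to
\[
|\Lambda(\tfrac12+s_1,\pi)|^2\prod_{j<n}|\Lambda(\tfrac12+\alpha_j,\pi)|^2\,d\mu(\pi).
\]
By Theorem \ref{thm:moment} and Lemma \ref{lem:shifts}, this is well defined, and
\begin{equation}\label{eq:key}
\mathbb E\,\Big|\frac{\Lambda(\frac12+s,\pi)}{\Lambda(\frac12+s_1,\pi)}\Big|^2\ll\frac\eta{\re s}\,\Big|\frac{\mathcal D(s)}{\mathcal D(s_1)}\Big|^2\qquad\big(0<\re s\le\tfrac23,\ |\im s|\le\tfrac\eta2\big).
\end{equation}

\subsection{Proofs of Theorems \ref{thm:strip} and \ref{thm:disc}}
Let $b\in\{\eta,\frac23\}$, and let $R$ be the rectangle $|\re s|<b$, $|\im s|<\eta/2$. Let $\mathcal G_R$ and $\omega_R$ be its Green function and harmonic measure with pole $s_1$. Put $d(\sigma+it)=\log|\mathcal D(|\sigma|+it)|$.

By the functional equation, $|\Lambda(\frac12+s,\pi)|$ is invariant under $s\mapsto-\overline s$. The Poisson--Jensen formula, concavity of the logarithm and \eqref{eq:key} now give
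\begin{align*}
\mathbb E\sum_{\rho-\frac12\in R}\mathcal G_R(\rho-\tfrac12)
&=\mathbb E\int_{\partial R}\log\Big|\frac{\Lambda(\frac12+s,\pi)}{\Lambda(\frac12+s_1,\pi)}\Big|\,d\omega_R(s)\\
&\le\frac12\int_{\partial R}\log\frac{C\eta}{|\re s|}\,d\omega_R(s)+\int_{\partial R}\big(d(s)-d(s_1)\big)\,d\omega_R(s).
\end{align*}
The function $d$ is continuous, and it is harmonic off the imaginary axis. By Green's formula and Lemma \ref{lem:shifts}(1), the last integral equals
\[
\frac1\pi\int_{-\eta/2}^{\eta/2}\mathcal G_R(it)\,\re\frac{\mathcal D'}{\mathcal D}(it)\,dt\ll1.
\]
The other integral is bounded above as well. Since $\mathcal G_R$ is bounded below on compact subsets of $R$, we obtain
\begin{equation}\label{eq:count}
\mathbb E\,\#\big\{\rho:|\re\rho-\tfrac12|\le\tfrac34b,\ |\im\rho|\le\tfrac14\eta\big\}\ll1.
\end{equation}
For $b=\eta$ the implied constant is absolute, by scaling. For $b=\frac23$ it depends only on a lower bound for $\eta$.

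Take $b=\eta$. Then some $\pi\in\mathcal F_n(q)$ has $O(1)$ zeros in the rectangle in \eqref{eq:count}. Hence there is a zero-free disc of radius $\gg\eta\asymp n/\log q$ with centre on the critical line. A twist by $|\det|^{it}$ moves the centre to $\frac12$. This proves Theorem \ref{thm:disc}.

Now take $b=\frac23$, and let $q$ be the least power of $3$ exceeding $e^{\lambda_1n}$, where $\lambda_1$ is a large absolute constant. Then $Q\le C^n$ and $\eta\asymp1$. By \eqref{eq:count}, some $\pi\in\mathcal F_n(q)$ has $O(1)$ zeros in the whole strip $|\im s|\le\eta/4$. Hence a substrip of height $\gg1$ is zero-free, and a twist centres it on the real axis. This proves Theorem \ref{thm:strip}. \qed

\subsection{Proof of Theorem \ref{thm:list}}
Let $q$ be the least power of $3$ exceeding $e^{\lambda_1n/u}$, with $\lambda_1$ so large that $\eta<u/4$. Then $\eta\asymp u$. Put
\[
\mathcal H_\pi(s)=\frac{\Lambda(\frac12+s,\pi)\,\mathcal D(s_1)}{\Lambda(\frac12+s_1,\pi)\,\mathcal D(s)}.
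\]
By \eqref{eq:key}, \eqref{eq:count} and Markov's inequality, we can choose $\pi=\pi_n$ with two properties. First, both zero counts in \eqref{eq:count} are bounded. Second, the integral of $|\mathcal H_\pi(s)|^2\re s$ over $0<\re s<\frac23$, $|\im s|<\eta/2$ is bounded.

As above, the count with $b=\frac23$ gives $\gap(\pi_n)\ge c(u)$. Under GRH, the count with $b=\eta$ gives $\gap(\pi_n)\ge cu$.

For the upper bound, suppose that for infinitely many $n$ a strip $|\im s-t_n|<u/2$ is zero-free. We pass to subsequences freely, and constants may now depend on $u$. In particular, we assume that $\eta\to\eta_\infty$. Let
\[
\phi_n(s)=\re\frac{\Lambda'}\Lambda(\tfrac12+s,\pi_n)=\sum_\rho\re\frac1{\frac12+s-\rho}.
\]
This function vanishes on the imaginary axis away from the zeros. By Stirling's formula and the Euler product,
\begin{equation}\label{eq:stirling}
\phi_n(s)=\tfrac12\log C(\im s,\pi_n)+O(n)\qquad(2\le\re s\le3).
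\end{equation}

The functions $\mathcal H_{\pi_n}$ form a normal family. They equal $1$ at $s_1$ and have no zeros with $\re s>\frac12$. By Hurwitz's theorem,
\begin{equation}\label{eq:near}
\phi_n(s)=\re(\mathcal D'/\mathcal D)(s)+O(1)\qquad\text{near }s=\tfrac35.
\end{equation}
In particular $\phi_n(\frac35)\ll n$. Harnack's inequality and \eqref{eq:stirling} give $\log C(0,\pi_n)\ll n$. So at least half of the archimedean parameters of $\pi_n$ are bounded.

Put $\ell_n=\log C(t_n,\pi_n)$. By \eqref{eq:stirling}, $\sum_\rho(1+|\im\rho-t_n|^2)^{-1}\ll\ell_n$. Hence the functions $\phi_n(s+it_n)/\ell_n$ are harmonic and locally bounded in the connected region
\[
\{\re s>\tfrac12\}\cup\{|\im s|<u/2\}.
\]
We may assume that they converge there. The limit vanishes on the imaginary axis. If $|t_n|\to\infty$, then $\ell_n/n\to\infty$, and \eqref{eq:stirling} shows that the limit is identically $\frac12$. This is a contradiction.

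We may therefore assume that $t_n$ converges, so that $\ell_n\asymp n$. The function $Z$ has no zeros with $\re z\ge0$. So we may also assume that $n^{-1}\re(\mathcal D'/\mathcal D)$ converges to a function $\phi$ that is harmonic in a neighbourhood of $\{\re s\ge0\}\setminus\{\pm i\eta_\infty\}$. By \eqref{eq:near} and analytic continuation, $\phi$ vanishes on an interval of the imaginary axis of length $u>2\eta_\infty$. By real analyticity, $\phi(it)=0$ either for all $t>\eta_\infty$ or for all $t<-\eta_\infty$. But $\re(\mathcal D'/\mathcal D)(\pm i)=X/2+O(n)$ with an absolute implied constant, so $\phi(\pm i)>0$.

This contradiction shows that $\gap(\pi_n)\le u$ for all large $n$. \qed

\begin{thebibliography}{99}

\bibitem{Bl} V. Blomer, \emph{Period integrals and Rankin--Selberg $L$-functions on $GL(n)$}, Geom. Funct. Anal. 22 (2012).

\bibitem{Bober} J. Bober, J. B. Conrey, D. W. Farmer, A. Fujii, S. Koutsoliotas, S. Lemurell, M. Rubinstein and H. Yoshida, \emph{The highest lowest zero of general $L$-functions}, J. Number Theory 147 (2015), 364--373.

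\bibitem{BO} A. Borodin and A. Okounkov, \emph{A Fredholm determinant formula for Toeplitz determinants}, Integral Equations Operator Theory 37 (2000).

\bibitem{CCM} E. Carneiro, V. Chandee and M. B. Milinovich, \emph{A note on the zeros of zeta and $L$-functions}, Math. Z. 281 (2015).

\bibitem{Ca} W. Casselman, \emph{The unramified principal series of $p$-adic groups I}, Compositio Math. 40 (1980).

\bibitem{CPS} J. W. Cogdell and I. I. Piatetski-Shapiro, \emph{Derivatives and $L$-functions for $GL_n$}, in: Representation theory, number theory, and invariant theory, Progr. Math. 323, Birkh\"auser, 2017.

\bibitem{CFKRS} J. B. Conrey, D. W. Farmer, J. P. Keating, M. O. Rubinstein and N. C. Snaith, \emph{Integral moments of $L$-functions}, Proc. London Math. Soc. 91 (2005).

\bibitem{CIS} J. B. Conrey, H. Iwaniec and K. Soundararajan, \emph{Small gaps between zeros of twisted $L$-functions}, Acta Arith. 155 (2012).

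\bibitem{DJN} J. Dobrowolski, S. Jana and R. Nunes, \emph{Regularized spectral expansion of a Rankin--Selberg period and moments}, arXiv:2609.01358.

\bibitem{Ge} S. I. Gelfand, \emph{Representations of the full linear group over a finite field}, Mat. Sb. 83 (1970).

\bibitem{GKLO} A. Gerasimov, S. Kharchev, D. Lebedev and S. Oblezin, \emph{On a Gauss--Givental representation of quantum Toda chain wave function}, Int. Math. Res. Not. (2006).

\bibitem{IS} T. Ishii and E. Stade, \emph{New formulas for Whittaker functions on $GL(n,\R)$}, J. Funct. Anal. 244 (2007).

\bibitem{JPSS} H. Jacquet, I. I. Piatetski-Shapiro and J. A. Shalika, \emph{Rankin--Selberg convolutions}, Amer. J. Math. 105 (1983).

\bibitem{Ja} S. Jana, \emph{The second moment of $\GL(n)\times\GL(n)$ Rankin--Selberg $L$-functions}, Forum Math. Sigma 10 (2022).

\bibitem{KRZ} P. K\"uhn, N. Robles and A. Zaharescu, \emph{The largest gap between zeros of entire $L$-functions is less than 41.54}, J. Math. Anal. Appl. 449 (2017).

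\bibitem{Li} J. E. Littlewood, \emph{Two notes on the Riemann zeta-function}, Proc. Cambridge Philos. Soc. 22 (1924).

\bibitem{Mi} S. D. Miller, \emph{The highest lowest zero and other applications of positivity}, Duke Math. J. 112 (2002).

\bibitem{Miy} M. Miyauchi, \emph{Whittaker functions associated to newforms for $GL(n)$ over $p$-adic fields}, J. Math. Soc. Japan 66 (2014).

\bibitem{MW} C. M{\oe}glin and J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge University Press, 1995.

\bibitem{On} L. Onsager, \emph{Electrostatic interaction of molecules}, J. Phys. Chem. 43 (1939).

\bibitem{Si} C. L. Siegel, \emph{On the zeros of the Dirichlet $L$-functions}, Ann. of Math. 46 (1945).

\bibitem{So} K. Soundararajan, \emph{Extreme values of zeta and $L$-functions}, Math. Ann. 342 (2008).

\bibitem{St} E. Stade, \emph{Archimedean $L$-factors on $GL(n)\times GL(n)$ and generalized Barnes integrals}, Israel J. Math. 127 (2002).

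\bibitem{Zh} T. Zhao, \emph{Upper bounds on gaps between zeros of $L$-functions}, arXiv:2511.13898.

\end{thebibliography}

\end{document}
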